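\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Ancient solutions to the Ricci flow with uniformly positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We consider ancient solutions to the Ricci flow, that is, families of metrics $g(t)$, $t\in(-\infty,0)$, on a connected $n$-manifold $M$ satisfying $\partial_t g=-2\,\Ric$. A solution is called complete if every time slice is complete; no curvature bound is implied. Given a curvature tensor $R$, an orthonormal four-frame, and $\lambda,\mu\in[0,1]$, we put
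\[Z_{\lambda,\mu}(R)=R_{1313}+\lambda^2R_{1414}+\mu^2R_{2323}+\lambda^2\mu^2R_{2424}-2\lambda\mu\,R_{1234}.\]
The weak PIC1 cone $\tilde C$ is defined by the inequalities $Z_{\lambda,1}\geq0$, and the weak PIC2 cone $\hat C$ by the inequalities $Z_{\lambda,\mu}\geq0$. In dimension $3$, we let $\tilde C=\{\Ric\geq0\}$. Let $I$ be the curvature tensor of the unit sphere. We call $R$ \emph{$\rho$-pinched} if $\scal\geq0$ and $R-\rho\,\scal\,I\in\tilde C$. For $n\geq4$, a solution is \emph{uniformly PIC} if there is a constant $\theta>0$ such that
\[Z_{1,1}(R)\geq\theta\,|R|>0\]
for all points, times, and four-frames. A metric is \emph{$\kappa$-noncollapsed} if $\vol B(x,r)\geq\kappa r^n$ whenever $\scal\leq r^{-2}$ on $B(x,r)$.

S.~Brendle, G.~Huisken, and C.~Sinestrari \cite{BHS} proved that a compact ancient solution of dimension $n\geq3$ which is $\rho$-pinched, with $\rho>0$ independent of time, has constant sectional curvature. T.~Yokota \cite{Y} replaced compactness by completeness. Under the weaker hypothesis of uniform PIC, the known classification results all assume noncollapsing. Suppose that a complete ancient solution is uniformly PIC, weakly PIC2, and $\kappa$-noncollapsed, and has bounded curvature. If $M$ is noncompact, the solution is a round cylinder, a quotient of one, or the Bryant soliton, by work of S.~Brendle and K.~Naff \cite{BN}. If $M=S^n$, it is a round sphere or Perelman's ancient solution, by work of S.~Brendle, P.~Daskalopoulos, K.~Naff, and N.~\v Se\v sum \cite{BDNS}. In the noncompact case, J.H.~Cho and Y.~Li \cite{CL} removed the PIC2 condition and the curvature bound for $n=4$ and $n\geq12$. After work of Z.~Chen \cite{Chen} and J.H.~Cho \cite{Cho}, S.~Brendle and R.~Tsiamis \cite{BT} recently extended this to all $n\geq4$.

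Our main result removes the noncollapsing assumption.

\begin{theorem}\label{main}
Let $(M,g(t))$ be a complete ancient solution to the Ricci flow of dimension $n\geq4$ which is uniformly PIC. Then, up to scaling and translation in time, its universal cover is one of the following: the shrinking round sphere $S^n$, the shrinking round cylinder $S^{n-1}\times\mathbb R$, the Bryant soliton, or Perelman's ancient solution on $S^n$.
\end{theorem}

All four solutions are uniformly PIC, and only the first is $\rho$-pinched for a fixed $\rho>0$. Thus Theorem \ref{main} contains the theorems of \cite{BHS} and \cite{Y} for solutions with positive scalar curvature (in dimension $3$, take the product with a line). Uniformity cannot be dropped, as the collapsed solutions with positive curvature operator in \cite{BBLL} show. The proof shows that the universal cover has bounded curvature and is noncollapsed, and then appeals to \cite{BN} and \cite{BDNS}.

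Our second result keeps the conclusion of \cite{BHS}, but allows the pinching to degenerate and requires it only along a sequence of times.

\begin{theorem}\label{log}
For each $n\geq3$ there is a constant $K=K(n)>0$ with the following property. Let $g(t)$ be an ancient solution to the Ricci flow on a compact $n$-manifold. Suppose that $g(t_k)$ is $\frac{K}{\log|t_k|}$-pinched for some sequence $t_k\to-\infty$. Then $g(t)$ has constant sectional curvature for all $t$.
\end{theorem}

The logarithmic rate is optimal in every dimension, since Perelman's solution is $\frac{c}{\log|t|}$-pinched for some $c>0$ and all large $|t|$ (Proposition \ref{oval}). We have not determined the best value of $K$. For uniformly PIC solutions, we do obtain an exact threshold:

\begin{corollary}\label{half}
Let $(M,g(t))$ be as in Theorem \ref{main}, and let $\lambda_1$ be the smallest eigenvalue of the Ricci tensor. If
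\[\limsup_{t\to-\infty}\Big(\log|t|\,\inf_M\frac{\lambda_1}{\scal}\Big)>\frac12,\]
then $g(t)$ has constant sectional curvature. This fails if $\frac12$ is replaced by a smaller number.
\end{corollary}

The main difficulty in Theorem \ref{main} is that blow-up sequences may collapse. In Section \ref{limits}, we apply the cone argument of \cite{BHS} to a compact family of local limits, which exist without an injectivity radius bound. In Section \ref{necks}, we show that a single neck forces a whole time slice to be noncollapsed, and we find such a neck in each steady soliton that can arise. Throughout, we use point selection and compactness arguments of R.~Hamilton \cite{H95} and G.~Perelman \cite{P}. The letters $N$ and $c$ denote positive constants which may change from line to line.

\section{Curvature cones}\label{cones}

The curvature tensor evolves by $D_tR=\Delta R+Q(R)$, where $Q$ is Hamilton's quadratic expression. By a \emph{cone} we mean a closed, convex, $O(n)$-invariant cone $C$ of algebraic curvature tensors which contains $I$ in its interior and satisfies $\scal>0$ on $C\setminus\{0\}$. In particular, $|R|\leq N\,\scal(R)$ on $C$. Let $C^*$ be the compact set of linear functionals $\omega$ with $\omega\geq0$ on $C$ and $\omega(I)=1$. We define
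\[\psi_C(R)=\min\{h\in\mathbb R:R+hI\in C\}=\max_{\omega\in C^*}\,(-\omega(R)).\]
We say that $C$ has \emph{margin} $\sigma\geq0$ if $\omega(Q(S))\geq\sigma\,\scal(S)^2$ whenever $S\in C$, $\omega\in C^*$, and $\omega(S)=0$. The cones $\tilde C$ and $\hat C$ are invariant under the ODE $\frac{d}{dt}R=Q(R)$, and hence have margin $0$ (see \cite{B08}, \cite{BS09}, \cite{H82}). By compactness, the transversally invariant cones of \cite{BHS} have positive margin. The following computation is standard (cf.\ \cite{BCW}, \cite{CL}).

\begin{lemma}\label{barrier}
If $C$ has margin $\sigma$, then along the Ricci flow the function $\psi=\psi_C(R)$ satisfies
\[(\partial_t-\Delta)\psi\leq-\sigma\,\scal(R+\psi I)^2+N|\psi|\,(|R|+|\psi|)\]
in the barrier sense. Here $N$ depends only on $n$ and a bound for $C^*$.
\end{lemma}

\textbf{Proof.}
At a given point, choose $\omega\in C^*$ with $\psi=-\omega(R)$, and extend it by parallel transport in space and time. Then $-\omega(R)$ is a smooth lower barrier for $\psi$, and $(\partial_t-\Delta)(-\omega(R))=-\omega(Q(R))$ at that point. Now compare $Q(R)$ with $Q(S)$, where $S=R+\psi I\in C$ and $\omega(S)=0$. \\

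The next result is known. Its proof uses neither noncollapsing nor a curvature bound.

\begin{proposition}[\cite{CL}, \cite{BT}]\label{pic2}
A complete ancient solution of dimension $n\geq4$ which is uniformly PIC is weakly PIC2.
\end{proposition}

\textbf{Proof.}
For $n=4$, the curvature operator is nonnegative by \cite[Section 4]{CL}. Let $n\geq5$. By \cite[Proposition 3.1]{CL}, the sum of the two smallest Ricci eigenvalues is at least $\delta\,\scal$ for some $\delta>0$. By \cite[Theorem 1.3]{BT}, the curvature tensor then lies in one member of a continuous family of transversally invariant cones which pinches toward $\tilde C$. By \cite[Theorem 3.3]{CL}, it lies in all subsequent members, and hence in $\tilde C$. Finally, a complete ancient solution which is weakly PIC1 is weakly PIC2 (see \cite[Lemma 4.2]{BCW} and \cite[Proposition 6.2]{LN}). \\

Until the end of Section \ref{proof}, we fix $n\geq4$ and $\theta>0$. We call a solution \emph{admissible} if $R\in\hat C$ and $Z_{1,1}(R)\geq\theta|R|$ everywhere. This condition passes to limits. Admissible solutions have nonnegative sectional curvature, so $g(t)$ is nonincreasing in $t$.

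Suppose that an admissible solution splits locally as a product with a line spanned by the unit vector $\xi$. Using the frames $\{e_1,e_2,e_3,\lambda e_4+\sqrt{1-\lambda^2}\,\xi\}$ (with $\lambda=0$ if $n=4$), we see that the $(n-1)$-dimensional factor is $\rho$-pinched, with $\rho=\rho(n,\theta)>0$.

We need a local form of a splitting theorem in \cite[Section 6]{B19}.

\begin{lemma}\label{split}
Let $g(t)$, $t\in(a,0]$, be an admissible, possibly incomplete, solution on a simply connected manifold. If $R\in\partial\hat C$ at some point at time $0$, then there is a time-independent vector field which is parallel and of unit length for every $g(t)$.
\end{lemma}

\textbf{Proof.}
By the strong maximum principle, there is $t_0\in[a,0]$ such that the solution is flat and stationary for $t\leq t_0$, and $\scal>0$ for $t>t_0$. We may assume $t_0<0$. Lemma \ref{barrier} and the strong maximum principle give $\psi_{\hat C}(R)\equiv0$.

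Fix $t\in(t_0,0)$ and choose $\lambda,\mu$ so that $Z_{\lambda,\mu}(R)$ vanishes on some frame. The set of such frames is invariant under parallel transport by \cite[Proposition 9]{BS08}, whose proof is local. If the holonomy group were $SO(n)$, averaging would give $\scal=0$. By the Berger--Simons theorem, $g(t)$ is therefore locally reducible, K\"ahler, quaternionic-K\"ahler, Ricci flat, or irreducible and locally symmetric of nonconstant curvature. The second, third, and fourth cases are incompatible with $Z_{1,1}>0$. So is the fifth, because a compact Einstein manifold with $Z_{1,1}>0$ has constant curvature \cite{B10}. Moreover, $Z_{1,1}>0$ excludes a product of two factors of dimension at least $2$.

Hence $g(t)$ has a parallel unit field $\xi$, and $\xi$ spans the kernel of $\Ric$. The evolution equation of $\Ric$ gives $(\partial_t\Ric)(\xi,\cdot)=0$. Thus $\partial_t\xi$ is a multiple of $\xi$, and it vanishes since $|\xi|=1$ and $\Ric(\xi,\xi)=0$. The assertion extends to the remaining times by continuity and stationarity. \\

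\begin{corollary}\label{cylinder}
Let $g(t)$, $t\leq0$, be a complete admissible solution on a simply connected manifold. If $g(0)$ is not flat and $R\in\partial\hat C$ at some point at time $0$, then the solution is a shrinking round cylinder $S^{n-1}\times\mathbb R$.
\end{corollary}

\textbf{Proof.}
The solution is the product of a line and a complete, $\rho$-pinched ancient solution. The latter has constant curvature by \cite{Y}.

\section{Limits without an injectivity radius bound}\label{limits}

A sequence $(M_k,g_k(t),x_k)$ of complete admissible solutions is called \emph{controlled} if $\scal(x_k,0)=1$ and there are numbers $A_k\to\infty$ such that $\scal\leq4$ on $B_{g_k(0)}(x_k,A_k)\times[-A_k,0]$.

\begin{proposition}\label{dichotomy}
Every controlled sequence has a subsequence for which one of the following holds at time $0$.
\begin{itemize}
\item[(a)] For each $A$ there is $c>0$ such that $R-cI\in\hat C$ on $B(x_k,A)$ for all large $k$.
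\item[(b)] For each $A$, uniformly on $B(x_k,A)$, the tensor $R$ converges modulo $O(n)$ to the curvature tensor of the cylinder $S^{n-1}\times\mathbb R$ with $\scal=1$, and $DR\to0$. Moreover, $\partial_t\scal(x_k,0)\to\frac2{n-1}$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
By Shi's estimates, all derivatives of $R$ are uniformly bounded on $B_{g_k(0)}(x_k,A_k/2)\times[-A_k/2,0]$. Let $y_k$ be points at bounded distance from $x_k$. We pull back $g_k(t)$ by the exponential map of $g_k(0)$ at $y_k$ to a ball $U\subset\mathbb R^n$ whose radius depends only on $n$. A subsequence converges smoothly to an admissible solution on $U\times(-\infty,0]$ (cf.\ \cite{G}), which we call a local limit.

If $\psi_{\hat C}(R(y_k,0))\to0$, then every local limit at $y_k$ splits by Lemma \ref{split}, and so has $R\in\partial\hat C$ throughout $U$. Proceeding in a bounded number of steps along a geodesic, we obtain $\psi_{\hat C}(R(y_k',0))\to0$ for any other sequence $y_k'$ at bounded distance from $x_k$. We may assume that $\psi_{\hat C}(R(x_k,0))$ converges. If the limit is negative, (a) follows.

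Suppose now that the limit is $0$. Let $\mathscr L$ be the closure, in $C^\infty_{\rm loc}$, of the set of all local limits. It is compact, and each of its members splits. Let $\mathscr K$ be the set of all curvature tensors $R'$ of the $(n-1)$-dimensional factors, at all points and times. These tensors are bounded and $\rho$-pinched. By a change of base point, a tensor which occurs at $(z,t)$ in one member of $\mathscr L$ also occurs at $(0,t)$ in another.

We claim that, if $\mathscr K$ lies in a cone $C$ of margin $\sigma>0$, then there is $\delta>0$ such that $R'-\delta\,\scal(R')\,I\in C$ for all $R'\in\mathscr K$. Put $u=\psi_C(R')+\delta\,\scal$. Where $u>0$, we have $|\psi_C(R')|\leq\delta\,\scal$ and $u\leq\delta\,\scal$. Recall that $(\partial_t-\Delta)\scal=2|\Ric|^2$. If $\delta$ is small in terms of $C$, Lemma \ref{barrier} therefore gives
\[(\partial_t-\Delta)u\leq-\tfrac\sigma2\,\scal^2\leq-u^2\qquad\text{where }u>0.\]
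Suppose that $u>\eta>0$ at some point of some member of $\mathscr L$. For small $\varepsilon\in(0,\eta^2)$, the supremum of $u+\varepsilon t$ over $\mathscr L\times U\times(-\infty,0]$ exceeds $\eta$. By compactness, it is attained at a point $(0,t)$ of some member. There we have $u>\eta$ and $(\partial_t-\Delta)u\geq-\varepsilon$, a contradiction. This proves the claim.

Consequently, in a continuous family of cones of positive margin, the set of parameters for which the cone contains $\mathscr K$ is open and closed. For $n-1\geq4$, we apply this to the two families in \cite[Section 4]{BHS}. The first contains the $\rho$-pinched tensors in one of its members, and its intersection lies in a member of the second. The intersection of the second consists of multiples of $I$.

For $n-1=3$, we use the cones $\{\Ric\geq s\,\scal\,\id\}$, $0<s<\frac13$. They have positive margin (cf.\ \cite{H82}). Indeed, if $m_1\leq m_2\leq m_3$ are the eigenvalues of the curvature operator, then under the ODE the derivative of $(m_1+m_2)/(m_1+m_2+m_3)$ is a positive multiple of $m_1^2(m_3-m_2)+m_2^2(m_3-m_1)$.

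In either case, $\mathscr K$ consists of multiples of $I$. By Schur's lemma, every member of $\mathscr L$ has $DR=0$ and $\partial_t\scal=\frac{2}{n-1}\scal^2$. Since $\scal(x_k,0)=1$, this implies (b). \\

The next lemma is a version of an injectivity radius estimate of Hamilton \cite[Section 25]{H95} and Chow, Knopf, and Lu \cite{CKL}. We include a proof, because our curvature bounds are only local.

\begin{lemma}\label{inj}
Suppose that (a) holds and that the diameter of $g_k(0)$ tends to infinity (or is infinite). Then the injectivity radius of $g_k(0)$ at $x_k$ is bounded below along a subsequence.
\end{lemma}

\textbf{Proof.}
Let $\Theta_k(L)\subset S^{n-1}$ be the set of initial directions of minimizing geodesics of length $L$ from $x_k$. After passing to a subsequence, these sets have Hausdorff limits for all integers $L$. The limits form a decreasing sequence of nonempty compact sets. Hence there is an integer $L_0\geq2$ such that, for each integer $L\geq L_0$ and all large $k$, the set $\Theta_k(L_0)$ lies in the $\frac14$-neighborhood of $\Theta_k(L)$. Let $c>0$ be a lower bound for the sectional curvature on $B(x_k,L_0+1)$, and fix $L>L_0+2+4/c$. Define
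\[\beta_k(y)=L-d(y,\partial B(x_k,L)).\]
This function is $1$-Lipschitz and vanishes at $x_k$. By Toponogov's theorem, $\beta_k\geq\frac34L_0$ on $\partial B(x_k,L_0)$. Hence its minimum on $\bar B(x_k,L_0)$ is attained at a point $y_k$ with $B(y_k,1)\subset B(x_k,L_0)$.

Suppose that $\alpha$ is a unit speed geodesic loop at $y_k$ of length less than $2$. Then $\beta_k\circ\alpha$ has an interior maximum, say at $s_0$. Let $\gamma$ be a shortest geodesic from $\alpha(s_0)$ to $\partial B(x_k,L)$, with endpoint $z$ and length $\ell\geq L-L_0$. The function $d(\alpha(s),z)$ has a minimum at $s_0$, so $\alpha'(s_0)\perp\gamma'(0)$. Let $E$ be the parallel extension of $\alpha'(s_0)$ along $\gamma$. The second variation formula for the field $(1-s/\ell)E$ gives
\[0\leq\frac1\ell-\int_0^\ell\Big(1-\frac s\ell\Big)^2R(E,\gamma',E,\gamma')\,ds\leq\frac1\ell-\frac c4<0.\]
Thus there is no such loop, and the injectivity radius at $y_k$ is bounded below. The same holds at $x_k$ by volume comparison and the Cheeger--Gromov--Taylor estimate.

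\section{Necks}\label{necks}

A point $x$ is the center of an \emph{$\varepsilon$-neck} if $(M,\scal(x)\,g,x)$ is $\varepsilon$-close in $C^{[1/\varepsilon]}$, on the ball of radius $1/\varepsilon$, to the cylinder $S^{n-1}\times\mathbb R$ with $\scal=1$. Nontrivial quotients are not allowed.

We use three facts about complete, weakly PIC2 ancient solutions with bounded curvature on compact time intervals.
\begin{itemize}
\item[(H1)] The inequality $\partial_t\scal+2\langle D\,\scal,v\rangle+2\,\Ric(v,v)\geq0$ holds for all vectors $v$. In particular, $\scal$ is nondecreasing in time \cite[Proposition 13]{B09}.
\item[(H2)] If $M$ is simply connected, $\Ric>0$, and $\scal$ attains its space-time maximum at an interior time $t_0$, then $g(t_0)$ is a steady gradient soliton \cite[Proposition 14]{B09}.
\item[(H3)] A nonflat solution has asymptotic volume ratio zero \cite[Lemma 4.5]{CW}.
\end{itemize}
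The following lemma is Perelman's argument from \cite[Section 11]{P}.

\begin{lemma}\label{volume}
Given $w,A>0$, there is $N$ with the following property. If $g(t)$, $t\leq0$, is a complete admissible solution with bounded curvature and $\vol B_{g(0)}(y,1)\geq w$, then $\scal\leq N$ on $B_{g(0)}(y,A)\times(-\infty,0]$.
\end{lemma}

\textbf{Proof.}
By (H1), it suffices to consider $t=0$. Take a sequence of counterexamples, and rescale at maximum points of $(A+1-d(y,\cdot))_+^2\,\scal$. By (H1), the resulting sequence is controlled. By the Bishop--Gromov inequality, a subsequence converges to a nonflat ancient solution with bounded curvature and positive asymptotic volume ratio. This contradicts (H3). \\

\begin{proposition}\label{oneneck}
There are constants $\varepsilon_0,\kappa_0>0$, depending only on $n$ and $\theta$, with the following property. Let $g(t)$, $t\leq0$, be a complete admissible solution with bounded curvature and $\scal>0$. If $g(0)$ contains an $\varepsilon_0$-neck, then $g(0)$ is $\kappa_0$-noncollapsed.
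\end{proposition}

\textbf{Proof.}
We work at time $0$. Let $\Lambda$ be four times the diameter of the sphere $S^{n-1}$ of scalar curvature $1$, and put
\[r(y)=\scal(y)^{-1/2},\qquad v(y)=r(y)^{-n}\vol B(y,\Lambda r(y)).\]
On the round cylinder, $v$ is a constant $v_0\geq\frac32\Lambda\vol(S^{n-1})$. On $(S^{n-1}/\Gamma)\times\mathbb R$ with $\Gamma$ nontrivial, we have $v\leq\Lambda\vol(S^{n-1})\leq\frac23v_0$. Let us call a point $y$ \emph{transitional} if $v(y)=\frac34v_0$.

We first claim that there is $A=A(n,\theta)\geq1$ such that no transitional point $y$ is the midpoint of a minimizing geodesic of length $2A\,r(y)$. Otherwise, we rescale a sequence of counterexamples so that $r(y)=1$. By Lemma \ref{volume}, a subsequence converges to a complete admissible ancient solution which contains a line at time $0$. By the splitting theorem and Corollary \ref{cylinder}, this time slice is $(S^{n-1}/\Gamma)\times\mathbb R$. This is incompatible with $v=\frac34v_0$.

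Let $x$ be the center of the $\varepsilon_0$-neck. We next claim that $d(x,y)>A\,r(y)$ for each transitional point $y$, provided that $\varepsilon_0$ is small. If not, Lemma \ref{volume} gives $r(y)\leq N\,r(x)$, where $N=N(n,\theta)$. Hence $d(x,y)\leq AN\,r(x)$. But for small $\varepsilon_0$ we have $v>\frac34v_0$ on $\bar B(x,AN\,r(x))$.

Now let $z\in M$ be arbitrary. If $v(z)\geq\frac34v_0$, put $y=z$. Otherwise, let $y$ be a transitional point on a minimizing geodesic from $x$ to $z$. In both cases, $v(y)\geq\frac34v_0$, and the two claims give $d(y,z)<A\,r(y)$.

Suppose that $\scal\leq s^{-2}$ on $B(z,s)$. Then $s\leq A\,r(y)$, since otherwise $y\in B(z,s)$ and $s\leq r(y)$. The Bishop--Gromov inequality yields
\[\frac{\vol B(z,s)}{s^n}\geq\frac{\vol B(z,(A+\Lambda)r(y))}{((A+\Lambda)r(y))^n}\geq\frac{3v_0}{4(A+\Lambda)^n}.\]
This completes the proof. \\

\begin{proposition}\label{soliton}
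Let $(M,g)$ be a complete admissible steady soliton with $\Ric=D^2f$ and positive sectional curvature. Suppose that $\scal\leq1=\scal(o)$ and $f(o)=0$, and let $\Sigma_s=\{f=s\}$. Then $M$ contains $\varepsilon$-necks for every $\varepsilon>0$. Moreover, there is a sequence $s_j\to\infty$ such that $\operatorname{diam}\Sigma_{s_j}=o(s_j)$.
\end{proposition}

\textbf{Proof.}
The identity $D\,\scal=-2\,\Ric(Df)$ gives $Df(o)=0$ and $\scal+|Df|^2=1$. Thus $f$ is $1$-Lipschitz, strictly convex, and comparable to $d(o,\cdot)$ at infinity. For $s>0$, the level set $\Sigma_s$ is diffeomorphic to $S^{n-1}$. The function $m(s)=\max_{\Sigma_s}\scal$ is decreasing, and $|Df|$ is bounded below on $\{f\geq1\}$. The associated Ricci flow satisfies
\begin{equation}\label{steady}
\partial_t\scal=2\,\Ric(Df,Df)=-\langle D\,\scal,Df\rangle\geq0.
\end{equation}

We first show that $m(s)\to0$. Suppose that $m(s)\to m_\infty>0$. Follow the integral curve of $Df$ from a maximum point of $\scal$ on $\Sigma_{j+1}$ back to $\Sigma_j$. Along this curve, $\scal$ changes by at most $m(j)-m(j+1)$. Hence the curve contains a point $x_j$ such that $\scal(x_j)\to m_\infty$ and $\Ric(Df,Df)(x_j)\to0$. The flows rescaled at $x_j$ form a controlled sequence. The smallness of $\Ric(Df,Df)$ excludes alternative (a) of Proposition \ref{dichotomy}, and by \eqref{steady} it excludes (b) as well. Thus $m(s)\to0$.

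By a theorem of Hamilton \cite[Theorem 20.2]{H95}, the function $s^2m(s)$ is unbounded. (Otherwise, the spheres $\Sigma_s$ would have bounded diameter and curvature tending to zero, contrary to Gromov's theorem on almost flat manifolds.) Choose $s_j\to\infty$ such that
\[s_j^2\,m(s_j)=\max_{s\leq s_j}s^2\,m(s)\to\infty.\]
Let $x_j\in\Sigma_{s_j}$ be a point with $\scal(x_j)=m(s_j)=:Q_j$. Then $\scal\leq4Q_j$ on $B(x_j,s_j/2)$, so the flows rescaled at $x_j$ form a controlled sequence.

Let $\nu=Df/|Df|$. By \eqref{steady} and Shi's estimates, $\Ric(\nu,\nu)=O(Q_j^2)=o(Q_j)$ on $B(x_j,AQ_j^{-1/2})$ for every $A$. Hence (b) holds along a subsequence, and $\nu$ is asymptotic to the axis of the cylindrical curvature tensor. The second fundamental form of $\Sigma_{s_j}$ is $\Ric/|Df|=O(Q_j)$. By the Gauss equation, the sectional curvatures of $\Sigma_{s_j}$ in these balls equal
\[\frac{(1+o(1))\,Q_j}{(n-1)(n-2)}.\]
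By Myers' theorem, this holds on all of $\Sigma_{s_j}$, and $\operatorname{diam}\Sigma_{s_j}\leq NQ_j^{-1/2}=o(s_j)$.

Since $\Sigma_{s_j}$ is simply connected, Klingenberg's injectivity radius estimate applies. Therefore, the rescaled level sets converge to the round sphere in the Lipschitz topology. Using the flow of $Df/|Df|^2$, we may write $g=|Df|^{-2}ds^2+h_s$, where $0\leq\partial_sh_s\leq NQ_j\,h_s$ for $s\geq s_j/2$. Since $Q_j\to0$ and $|Df|\to1$, the manifolds $(M,Q_jg,x_j)$ converge to $S^{n-1}\times\mathbb R$ in the pointed Lipschitz topology. The convergence is smooth by the derivative estimates.

\section{Proof of Theorem \ref{main}}\label{proof}

We may assume that $M$ is simply connected. By Proposition \ref{pic2}, the solution is admissible. If $R\in\partial\hat C$ at some point and time, then $M$ is diffeomorphic to $S^{n-1}\times\mathbb R$ by Corollary \ref{cylinder}. By the Gromoll--Meyer theorem, $M$ carries no complete metric of positive sectional curvature. Hence $R$ meets $\partial\hat C$ at every time, and the solution is a shrinking cylinder.

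For the rest of this section, we assume that $R$ lies in the interior of $\hat C$ at all points and times. We fix a point $p\in M$.

\begin{lemma}\label{eternal}
Let $S_k<T<0$, and suppose that the suprema
\[\sup_{M\times[S_k,T]}\min\{t-S_k,T-t\}\,\scal\]
tend to infinity (or are infinite). Then there are points $(x_k,t_k)\in M\times[S_k,T]$ such that $Q_k=\scal(x_k,t_k)$ satisfies $Q_k(T-t_k)\to\infty$, and a subsequence of $(M,Q_kg(t_k),x_k)$ converges smoothly to a soliton as in Proposition \ref{soliton}, with base point $o$.
\end{lemma}

\textbf{Proof.}
Let
\[w_k(x,t)=\min\big\{t-S_k,\;T-t,\;(r_k-d_{g(T)}(p,x))_+^2\big\}.\]
We choose $r_k$ so large that the maximum of $w_k\,\scal$ on $M\times[S_k,T]$ tends to infinity, and let $(x_k,t_k)$ be a maximum point. Since $g(t_k)\geq g(T)$, the function $\sqrt{w_k}$ differs from its value at $(x_k,t_k)$ by at most $2AQ_k^{-1/2}$ on the set
\[\{d_{g(t_k)}(x,x_k)\leq AQ_k^{-1/2},\ |t-t_k|\leq A^2Q_k^{-1}\}.\]
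Hence $\scal\leq(1+o(1))Q_k$ on this set, for every $A$. The rescaled flows are thus controlled, and Shi's estimates imply that $\partial_t\scal\to0$ at their base points. This excludes (b), so (a) holds along a subsequence.

The rescaled diameters tend to infinity. Otherwise, $M$ would be compact, and (a) would give a uniform positive lower bound for the rescaled scalar curvature. The rescaled flows would then become singular within a bounded time, which they do not.

By Lemma \ref{inj}, a subsequence converges to a complete, noncompact, admissible solution, defined for all $t\in\mathbb R$, with $\scal\leq1=\scal(o,0)$. The limit has positive sectional curvature at time $0$, and so is diffeomorphic to $\mathbb R^n$. No time slice is flat, because the curvature is bounded. By Corollary \ref{cylinder}, the sectional curvature is positive at all times. The assertion now follows from (H2). \\

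\begin{proposition}\label{bounded}
The curvature is bounded on $M\times(-\infty,T]$ for every $T<0$.
\end{proposition}

\textbf{Proof.}
By (H1), it suffices to prove boundedness on compact time intervals. If this fails, then $M$ is noncompact, and Lemma \ref{eternal} applies on a fixed interval $[S,T]$. We have $Q_k\to\infty$, so $d_k=d_{g(t_k)}(p,x_k)\to\infty$. We may assume that $t_k\to t_\infty\in[S,T]$.

Choose $q_k$ with $d_{g(t_k)}(x_k,q_k)=2d_k$. After rescaling by $Q_k$, minimizing geodesics from $x_k$ to $p$ and to $q_k$ subconverge to two rays from $o$ in the soliton. These rays meet $\Sigma_{s_j}$ at distance at least $s_j$ from $o$, at points whose mutual distance is $o(s_j)$. By the monotonicity of comparison angles, the comparison angle of the triangle $p\,x_k\,q_k$ at $x_k$ tends to $0$. Consequently, $d_{g(t_k)}(p,q_k)=(1+o(1))d_k$, and the comparison angle at $p$ tends to $\pi$.

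Using monotonicity again, we see that minimizing geodesics from $p$ to $x_k$ and to $q_k$ subconverge to the two halves of a line in $(M,g(t_\infty))$. This contradicts the positivity of the sectional curvature. \\

\begin{proposition}\label{noncollapsed}
There is $\kappa>0$ such that $g(t)$ is $\kappa$-noncollapsed for all $t<0$.
\end{proposition}

\textbf{Proof.}
We first observe that it suffices to find $w>0$ and times $t_k\to-\infty$ such that, in the metric $g(t_k)$,
\begin{equation}\label{slice}
\vol B(y,r)\geq wr^n\quad\text{whenever }r^2\leq|t_k|\text{ and }\scal\leq r^{-2}\text{ on }B(y,r).
\end{equation}
This follows from \cite[Section 7]{P}. Indeed, let $l$ be the reduced distance from an arbitrary point $(x,t_0)$, and let $\tau_k=t_0-t_k$. There is a point $y_k$ with $l(y_k,\tau_k)\leq n/2$, and (H1) implies $|Dl|^2+\scal\leq3l/\tau$. Hence $l$ and $\tau_k\,\scal$ are bounded by $N(n)$ on $B_{g(t_k)}(y_k,\sqrt{\tau_k})$. By \eqref{slice}, the reduced volume at $\tau_k$ is at least $c(n)w$. By monotonicity, the same bound holds for all $\tau>0$. Together with (H1), the argument of \cite[Section 7.3]{P} then gives noncollapsing at $(x,t_0)$, with $\kappa=\kappa(n,w)$.

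We now distinguish three cases.

\emph{Case 1: $|t|\,\scal$ is unbounded on $M\times(-\infty,-1]$.} We apply Lemma \ref{eternal} with $T=-1$ and suitable $S_k\to-\infty$. The numbers $Q_k$ are bounded by Proposition \ref{bounded}, so $t_k\to-\infty$. By Proposition \ref{soliton}, the metric $g(t_k)$ contains an $\varepsilon_0$-neck for large $k$. Proposition \ref{oneneck} gives \eqref{slice}.

\emph{Case 2: $\scal\leq N/|t|$ for $t\leq-1$, and $M$ is noncompact.} This case is due to Cheng and Zhang \cite{CZ}. The sectional curvature is positive, so the Gromoll--Meyer estimate bounds the injectivity radius of $g(t)$ below by $c\sqrt{|t|}$. This implies \eqref{slice}.

\emph{Case 3: $\scal\leq N/|t|$ for $t\leq-1$, and $M$ is compact.} We show that the solution is a round sphere. (For noncollapsed solutions with positive curvature operator, this is a theorem of Ni \cite{Ni}.) By \cite{BHS}, it suffices to find $\rho>0$ such that $R-\rho\,\scal\,I\in\hat C$ for all sufficiently negative $t$. Suppose that there is no such $\rho$. Then there are times $t_k\to-\infty$ at which $\max_M\psi_{\hat C}(R)/\scal\to0$.

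We rescale at a maximum point of $\scal(\cdot,t_k)$. By (H1), this gives a controlled sequence. The distance distortion estimate \cite[Lemma 8.3]{P} yields $\operatorname{diam}(M,g(t))\leq N\sqrt{|t|}$ for $t\leq-1$, so the rescaled diameters are bounded. By the choice of $t_k$, alternative (a) is excluded. Thus, along a subsequence, (b) holds on all of $M$.

For large $k$, the smallest Ricci eigenvalue is simple and uniformly separated from the others. Since $M$ is simply connected, there is a global unit eigenvector field $\xi_k$, and $D\xi_k\to0$ uniformly. Hence the Hodge Laplacian on one-forms has an eigenform $\alpha_k$ whose eigenvalue $\mu_k$ tends to $0$. As $b_1(M)=0$, at least one of $d^*\alpha_k$ and $d\alpha_k$ is nonzero.

In the first case, $\mu_k$ is a nonzero eigenvalue on functions. This contradicts the Li--Yau eigenvalue bound, since $\Ric\geq0$ and the diameter is bounded. In the second case, $\mu_k$ is an eigenvalue on two-forms. On the cylinder with $\scal=1$, the curvature term in the Weitzenb\"ock formula for two-forms has eigenvalues
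\[\frac1{n-1}\qquad\text{and}\qquad\frac{2(n-3)}{(n-1)(n-2)}.\]
Both are positive for $n\geq4$. By (b), $\mu_k$ is bounded away from zero, which is again a contradiction. \\

We can now finish the proof of Theorem \ref{main}. On each interval $(-\infty,T]$ with $T<0$, the solution is uniformly PIC, weakly PIC2, and $\kappa$-noncollapsed, and has bounded curvature. If $M$ is noncompact, it is the Bryant soliton by \cite{BN}, since the sectional curvature is positive. If $M$ is compact, then $M$ is diffeomorphic to $S^n$ by \cite{BS09}, and the solution is a round sphere or Perelman's solution by \cite{BDNS}.

\section{Proof of Theorem \ref{log}}

In this section, $n\geq3$ and all constants depend only on $n$. For $b\geq0$, put $a=b+\frac{n-2}2b^2$. We use the transformation of B\"ohm and Wilking \cite{BW},
\[\ell_b(S)=S+b\,\Ric(S)\owedge\id+\tfrac1n(a-b)\,\scal(S)\,\id\owedge\id,\]
where $\id\owedge\id=2I$. Let $C_b=\ell_b(\tilde C)$ and $\psi_b=\psi_{C_b}$.

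\begin{lemma}\label{bw}
There is $b_*\in(0,1)$ such that the following statements hold for $b,b'\in[0,b_*]$.
\begin{itemize}
\item[(i)] $C_b$ has margin $cb^2$.
\item[(ii)] $|\psi_b(R)-\psi_{b'}(R)|\leq N|b-b'|\,|R|$.
\item[(iii)] Every tensor in $C_b$ is $cb^2$-pinched. If $b\leq c\rho$, then $C_b$ contains every $\rho$-pinched tensor.
\end{itemize}
\end{lemma}

\textbf{Proof.}
Write $\Ric=\Ric(S)$, and let $\Ric_0$ be its trace-free part. By \cite{BW}, we have $\ell_b^{-1}Q(\ell_bS)=Q(S)+D_b(S)$, where
\[D_b(S)=2a\,\Ric\owedge\Ric+2b^2\,\Ric_0^2\owedge\id+\frac{b^2(2-4b-n(n-2)b^2)}{n(1+2(n-1)a)}\,|\Ric_0|^2\,\id\owedge\id.\]
Let $S\in\tilde C$ and let $b$ be small. Since $\Ric\geq0$, all three terms are nonnegative curvature operators. If $|\Ric_0|\geq\frac1{2n}\scal(S)$, the last term is at least $cb^2\scal(S)^2I$. Otherwise, $\Ric\geq\frac1{2n}\scal(S)\,\id$, and the first term has this property.

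Suppose that $\omega\in C_b^*$ vanishes at $\ell_b(S)$. Then $\omega\circ\ell_b$ is nonnegative on $\tilde C$ and vanishes at $S$, so it is nonnegative at $Q(S)$. Since $\ell_b(I)=(1+2(n-1)a)I$, we obtain $\omega(Q(\ell_bS))\geq cb^2\scal(S)^2$. This proves (i).

Statement (ii) follows from $\psi_b=(1+2(n-1)a)\,\psi_0\circ\ell_b^{-1}$, since $\psi_0$ is Lipschitz. The first part of (iii) follows from the formula for $\ell_b$, because $\Ric\owedge\id\geq0$. Finally, a $\rho$-pinched tensor satisfies $\psi_b(R)\leq(Nb-\rho)\,\scal(R)$ by (ii). \\

The following interior estimate is a quantitative form of the one in \cite{BHS}. The iteration is modeled on the construction of pinching sets in \cite{BW}.

\begin{proposition}\label{interior}
There are constants $K_0,\rho_0>0$ with the following property. Let $g(t)$, $t\in[0,T]$, be a solution to the Ricci flow on a compact $n$-manifold. If $g(0)$ is $\rho$-pinched for some $\rho\in(0,\rho_0]$, then
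\[R_{g(t)}+\frac{e^{K_0/\rho}}{t}\,I\]
is $\rho_0$-pinched for all $t\in(0,T]$.
\end{proposition}

\textbf{Proof.}
Put $b_0=c\rho$, with $c$ as in Lemma \ref{bw}(iii). We may assume that $b_0<b_*/2$. By Hamilton's maximum principle, $R\in C_{b_0}$ at all times. In particular, $|R|\leq N\,\scal$. Define $b_{j+1}=b_j+\eta b_j^2$, where $\eta\in(0,1)$ will be chosen small in terms of $n$. We claim that
\begin{equation}\label{induction}
\psi_{b_j}(R)\leq2^j/t\qquad\text{as long as }b_j\leq b_*.
\end{equation}
This is clear for $j=0$. Assume that it holds for $j$, and let $u=\psi_{b_{j+1}}(R)$. Suppose that the maximum of $tu$ on $M\times[0,T]$ exceeds $2^{j+1}$. At a maximum point, $u>0$ and $u\geq2\psi_{b_j}(R)$. Therefore,
\[u\leq2(u-\psi_{b_j}(R))\leq N\eta\,b_j^2\,\scal.\]
If $\eta$ is small, Lemmas \ref{barrier} and \ref{bw} give
\[(\partial_t-\Delta)u\leq-(c-N\eta)\,b_j^2\,\scal^2\leq-u^2\]
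at this point. Hence $0\leq u-tu^2$, and so $tu\leq1$. This contradiction proves \eqref{induction}.

Let $J$ be the first index with $b_J\geq b_*/2$; then $b_J\leq b_*$. Each step decreases $1/b_j$ by at least $\eta/2$, so $J\leq2/(\eta b_0)$. Thus $2^J\leq e^{K_0/\rho}$ for a suitable $K_0$. The assertion follows from \eqref{induction} and Lemma \ref{bw}(iii). \\

To prove Theorem \ref{log}, we take $K=2K_0$ and apply Proposition \ref{interior} with initial time $t_k$. For fixed $t$ and large $k$, the tensor
\[R_{g(t)}+\frac{|t_k|^{1/2}}{t-t_k}\,I\]
is $\rho_0$-pinched. Letting $k\to\infty$, we find that $g(t)$ is $\rho_0$-pinched for all $t$. By \cite{BHS}, it has constant sectional curvature.

\section{The pinching of Perelman's solution}

In this last section, we prove the sharpness statements. Perelman's solution in dimension $n\geq3$ has the form $dz^2+F(z,t)^2g_{S^{n-1}}$. Its curvature operator is positive, with eigenvalues $K_1=-F_{zz}/F$ and $K_2=(1-F_z^2)/F^2$. Put $L=\log|t|$ and $\zeta=z/\sqrt{|t|}$. The following facts are proved in \cite{ABDS} for $n=3$ and in \cite{BDNS} for $n\geq4$. First, as $t\to-\infty$,
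\begin{equation}\label{asymptotics}
\frac{F^2}{2(n-2)|t|}=1-\frac{\zeta^2-2}{4L}+o\Big(\frac1L\Big)
\end{equation}
on bounded intervals of $\zeta$. By interior parabolic estimates, this expansion may be differentiated in $\zeta$. Second, for a fixed small $\varepsilon$ and large $|t|$, every point outside two caps about the poles is the center of an $\varepsilon$-neck. After rescaling, the caps converge to a fixed ball in the Bryant soliton, and $|t|\,\scal\to\infty$ uniformly on them.

\begin{proposition}\label{oval}
On Perelman's solution, the function $u=\lambda_1/\scal$ satisfies
\[\lim_{t\to-\infty}\Big(\log|t|\,\min_Mu\Big)=\frac12.\]
Moreover, there is $c>0$ such that $g(t)$ is $\frac c{\log|t|}$-pinched for large $|t|$.
\end{proposition}

\textbf{Proof.}
By \eqref{asymptotics}, $u=(\frac12+o(1))/L$ on bounded intervals of $\zeta$. This gives the upper bound. For the lower bound, we define
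\[\mathcal P=\partial_t-\Delta-2\langle D\log\scal,D\,\cdot\,\rangle,\qquad V=\frac{2|t|}{n-1}-\frac1{\scal}.\]
Let $\lambda_r=(n-1)K_1$ and $\lambda_o=K_1+(n-2)K_2$ be the radial and orbital Ricci eigenvalues. In the barrier sense, $\frac12(\partial_t-\Delta)\lambda_1$ is at least $\lambda_r\lambda_o$ if $\lambda_r\leq\lambda_o$, and at least $\lambda_o^2+K_1(\lambda_r-\lambda_o)$ otherwise. In both cases, this is at least $\lambda_1|\Ric|^2/\scal$, because
\[\frac{|\Ric|^2}{\scal}=\lambda_o+\frac{\lambda_r(\lambda_r-\lambda_o)}{\scal},\qquad\frac{\lambda_r\lambda_o}{\scal}\leq K_1.\]
Hence $\mathcal Pu\geq0$. By the Cauchy--Schwarz inequality, we also have
\[\mathcal PV=\frac{2|\Ric|^2}{\scal^2}-\frac2{n-1}\geq\frac{2(1-u)^2-2}{n-1}\geq-2u.\]

Fix $A>2$. We claim that
\begin{equation}\label{initial}
Au+\frac V{|t|}\geq\frac{A-2}{2L}
\end{equation}
on $M$ for all large $|t|$. Choose $\zeta_0>0$ with $\zeta_0^2=3+(n-1)A$. The inequality $\scal\geq(n-1)(n-2)K_2$ and \eqref{asymptotics} give
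\[\frac V{|t|}\geq\frac{\zeta^2-2+o(1)}{2(n-1)L}\qquad\text{for }|\zeta|\leq\zeta_0.\]
This proves \eqref{initial} for $|\zeta|\leq\zeta_0$. For $|\zeta|\geq\zeta_0$, the concave function $F$ decreases toward the poles. On necks, we have $K_1<K_2$, and the identity $\partial_zK_2=2F_z(K_1-K_2)/F$ shows that $K_2$ increases toward the poles. Therefore, $V/|t|\geq A/(2L)$ at all neck points with $|\zeta|\geq\zeta_0$. On the caps, $V/|t|\to\frac2{n-1}$. This proves \eqref{initial}.

For a very negative time $s$, the function $W=V+(A|s|+2(t-s))u$ satisfies $\mathcal PW\geq0$ for $t\geq s$. By \eqref{initial} and the maximum principle, $W\geq\frac{(A-2)|s|}{2\log|s|}$ for $t\geq s$. Given $t$, we choose $s=t(\log|t|)^2$. Since $V\leq|t|$, we obtain
\[(A+2)\,u\geq\frac{A-2}{2\log|s|}-\frac1{(\log|t|)^2}.\]
The lower bound follows by letting $t\to-\infty$ and then $A\to\infty$.

Finally, the smallest eigenvalue of the curvature operator equals $u\,\scal/(n-1)$ on the necks, and is at least $c\,\scal$ on the caps. This gives the second assertion. \\

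Corollary \ref{half} now follows from Theorem \ref{main}. Indeed, $\inf_M\lambda_1/\scal=0$ on the cylinder and on the Bryant soliton, while on Perelman's solution the limit in question equals $\frac12$.

\end{document}
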